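\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\norm}{Norm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\mP}{\mathfrak{P}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}
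\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[The D\'enes equation]{The Asymptotic D\'enes Conjecture for One-Third of Real Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{D\'enes equation, level lowering, Cartan subgroup, closed geodesic, formal immersion}
\subjclass[2020]{Primary 11D41, Secondary 11F67, 11F80, 11G18}

\begin{abstract}
Let $d>5$ be squarefree with $d\equiv 5 \pmod 8$. We prove that, for all primes $p$ beyond an effective bound, the equation $x^p+y^p=2z^p$ has no solutions in $\Q(\sqrt d)$ apart from those with $xyz=0$ or $x=y=z$. The same is true for almost all squarefree $d\equiv 1 \pmod 8$. The main step is an answer to Serre's uniformity question for elliptic curves with full $2$-torsion over real quadratic fields of odd discriminant.
\end{abstract}

\maketitle

\section{Introduction}

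The question of whether three $n$-th powers can be in arithmetic progression, that is, of solving
\begin{equation}\label{eqn:Denesn}
x^n+y^n=2z^n,
\end{equation}
was studied for small $n$ by Euler and Legendre. In 1952 D\'enes \cite{Denes} conjectured that for odd prime $n$ all solutions in non-zero integers have $x=y=z$. This was proved by Ribet \cite{Ribet} for $n\equiv 1\pmod 4$, and in general by Darmon and Merel \cite{DM}.

Over real quadratic fields much is known about the neighbouring equations. Fermat's Last Theorem holds for large prime exponents over five-sixths of these fields by work of Freitas and Siksek \cite{FS}, and over almost all of them by work of Freitas and Kraus \cite{FK}. Kumar and Sahoo \cite{KS} and Sahoo \cite{Sahoo} have results of the same kind for $x^p+y^p=2^rz^p$ with $r=2$, $3$ and $r\ge 5$. For $r=1$, however, they exclude only those solutions whose coordinates have unequal valuations at a prime above $2$ (see \cite[Theorem 1.6]{Sahoo}). The remaining solutions resemble $(1,1,1)$ too closely for their arguments to apply. In this paper we remove the restriction.

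Let $K$ be a real quadratic field and $p$ an odd prime. We call
\begin{equation}\label{eqn:Denes}
a^p+b^p=2c^p,\qquad a,b,c\in K,
\end{equation}
the \textbf{D\'enes equation with exponent $p$ over $K$}, and we call a solution \textbf{trivial} if $abc=0$ or $a=b=c$.

\begin{thm}\label{thm:inert}
Let $d>5$ be squarefree with $d\equiv 5\pmod 8$, and let $K=\Q(\sqrt d)$. There is an effectively computable constant $C_K$ such that, for every prime $p>C_K$, all solutions to \eqref{eqn:Denes} are trivial.
\end{thm}

\begin{thm}\label{thm:split}
The conclusion of Theorem~\ref{thm:inert} holds for all squarefree $d>1$ with $d\equiv 1\pmod 8$ outside a set of density zero.
\end{thm}

Together the two theorems cover one-third of the squarefree $d>1$. They rest on the following result, which is of independent interest.

\begin{thm}\label{thm:unif}
Let $d>1$ be squarefree with $d\equiv 1\pmod 4$, and let $K=\Q(\sqrt d)$. Let $E/K$ be an elliptic curve with $E[2]\subseteq E(K)$, and let $p$ be a prime.
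\begin{enumerate}
\item[(i)] If $p>4000d^4$ and the image of $\rb_{E,p}$ lies in the normalizer of a Cartan subgroup, split or non-split, then $j(E)\in\OO_K[1/6]$.
\item[(ii)] If $E$ does not have complex multiplication, and $p$ exceeds an effectively computable constant depending only on $K$, then $\rb_{E,p}$ is surjective.
\end{enumerate}
\end{thm}

Over $\Q$, the corresponding statements are due to Darmon and Merel \cite[Theorem 8.1]{DM} and Lemos \cite{Lemos}. Over larger fields there are related results for $\Q$-curves \cite{Ellenberg}, \cite{LeFourn} and for semistable curves \cite{AS}, but our Frey curves need not belong to either class. \c{T}urca\c{s} \cite{Turcas} has deduced Serre uniformity over all number fields from the Bombieri--Lang conjecture. As reported in \cite[Section 1.4]{Turcas}, Alp\"oge has just announced proofs of Serre uniformity and of Vojta's conjecture, which would have consequences going well beyond the theorems above. The announcement does not include the proofs, and nothing here depends on it.

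\medskip
\noindent\textbf{Remark.} Over the fields in Theorems~\ref{thm:inert} and~\ref{thm:split}, every three-term progression of non-zero $n$-th powers is constant once the \emph{integer} $n$ is large. This is clear if $n$ has an odd prime factor exceeding $C_K$. Otherwise $n$ has a divisor $m\ge 4$ bounded in terms of $K$. A solution to \eqref{eqn:Denesn} then gives the point $((x/z)^{n/m},(y/z)^{n/m})$ on the curve $X^m+Y^m=2$, which has finitely many $K$-points by Faltings' theorem. Comparing heights, we get $x/z$, $y/z\in\{\pm1\}$ for large $n$. This bound on $n$ is ineffective.

\subsection{An outline of the proof and its obstacles}
To a non-trivial solution of \eqref{eqn:Denes} we attach the Frey curve
\begin{equation}\label{eqn:Frey}
E_{a,b,c}\;:\;Y^2=X(X-a^p)(X+b^p).
\end{equation}
The method of \cite{FS} shows that its mod $p$ representation is that of a curve with $j$-invariant $1728$. This is no contradiction, as $E_{1,1,1}$ is such a curve. It does put the image in the normalizer of a Cartan subgroup. Like Darmon and Merel, we then want to use Mazur's formal immersion method \cite{Mazur} to show that the $j$-invariant is integral. Over $K$ two things stand in the way.
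\begin{enumerate}
\item[(a)] We need a quotient of the modular Jacobian having rank zero over $K$. Thus we need a newform $f$ for which $L(f,1)$ and $L(f\otimes\chi_K,1)$ are both non-zero.
\item[(b)] We need a differential on that quotient which does not vanish at a given cusp modulo a given prime. On a Cartan curve the first Fourier coefficient of an eigenform is in general an exponential sum, depending on the local component of the form at $p$. An arbitrary newform as in (a) need not have the required property.
\end{enumerate}

For (a) we use Waldspurger's theorem, which reduces the problem to showing that a cycle of closed geodesics attached to $K$ is non-zero in homology. We do this in Section~\ref{sec:nonvan} by computing an intersection number. The use of intersection numbers to produce rank zero quotients goes back to Merel \cite{Merel}, and toric periods (for imaginary quadratic fields) were used for this purpose by Parent \cite{Parent}. Our argument gives a suitable newform for \emph{each} irreducible representation of $\PGL_2(\F_p)$ of dimension greater than one, apart from the Steinberg representation. This is what overcomes (b): in Section~\ref{sec:group} we show that the exponential sums cannot vanish modulo the given prime for all of these representations at once.

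\subsection{Notation}
Throughout, $d>1$ is squarefree, $d\equiv1\pmod 4$, and $K=\Q(\sqrt d)$ has quadratic character $\chi_K$. We let $S$ be the set of primes of $K$ above $2$; thus $\ord_\mP(2)=1$ for $\mP\in S$. The ring of $S$-integers is $\OO_S$. We fix a set $\cH$ of prime ideals not dividing $6$, one from each ideal class. The decomposition and inertia groups at a prime $\fq$ of $K$ are $G_\fq$ and $I_\fq$, and $\rb_{E,p}$ is the representation of $\Gal(\overline K/K)$ on $E[p]$. We say that $p$ is \textbf{large} if it exceeds an effectively computable constant depending only on $K$. We regard $\overline\Q$ as a subfield of $\C$.

\section{Level Lowering}

We quote two results. The first combines the modularity theorem of Freitas, Le Hung and Siksek \cite{FHS} with \cite[Theorems 6 and 7]{FS}; the level lowering in it is due to Fujiwara, Jarvis and Rajaei.

\begin{thm}\label{thm:ll}
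Let $E/K$ have conductor $\cN$ and local minimal discriminants $\Delta_\fq$. Let $\cN_p$ be obtained from $\cN$ by removing the primes $\fq\Vert\cN$ with $p\mid\ord_\fq(\Delta_\fq)$. Suppose that $p$ is large, and that at each $\fq\mid p$ the curve $E$ is semistable and $p\mid\ord_\fq(\Delta_\fq)$. Then $\rb_{E,p}$ is irreducible, and $\rb_{E,p}\sim\rb_{\ff,\varpi}$, where $\ff$ is a Hilbert newform over $K$ of parallel weight $2$, trivial character and level $\cN_p$, and $\varpi\mid p$ is a prime of its coefficient field.
\end{thm}

The second is due to Blasius and Hida; see \cite[Theorem 8]{FS}.

\begin{thm}\label{thm:ES}
Let $\ff$ be a Hilbert newform over $K$ of parallel weight $2$ and trivial character with rational eigenvalues. If its local component at some finite prime is in the discrete series, then there is an elliptic curve over $K$ with the same conductor and $L$-function as $\ff$.
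\end{thm}

We shall also use a standard consequence of the theory of the Tate curve \cite[Lemma 3.4]{FS}: for $p\ge5$ and $\fq\nmid p$,
\begin{equation}\label{eqn:inertia}
p\mid\#\rb_{E,p}(I_\fq)\quad\Longleftrightarrow\quad \ord_\fq(j(E))<0\ \text{ and }\ p\nmid\ord_\fq(j(E)).
\end{equation}

\section{The Frey Curve}

Let $(a,b,c)$ be a non-trivial solution to \eqref{eqn:Denes} with $p\ge5$. After multiplying it by an element of $K^*$ we may assume that $a\OO_K+b\OO_K+c\OO_K=\fm$ for some $\fm\in\cH$. The curve $E=E_{a,b,c}$ in \eqref{eqn:Frey} has
\begin{equation}\label{eqn:inv}
c_4=16(4c^{2p}-a^pb^p),\qquad \Delta=64(abc)^{2p},\qquad j=c_4^3/\Delta.
\end{equation}

\begin{lem}\label{lem:local}
The curve $E$ has the following properties.
\begin{enumerate}
\item[(i)] At $\fq\notin S\cup\{\fm\}$ it is semistable and $p\mid\ord_\fq(\Delta_\fq)$. The reduction is multiplicative if and only if $\fq\mid abc$.
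\item[(ii)] Either $\ord_\fm(j)\ge0$ or $p\mid\ord_\fm(j)$.
\item[(iii)] Let $\mP\in S$. If $\mP\mid c$ then $p\mid\#\rb_{E,p}(I_\mP)$. If $\mP\nmid c$ then $\ord_\mP(\cN)=5$.
\end{enumerate}
\end{lem}
\begin{proof}
A prime $\fq\notin S\cup\{\fm\}$ divides at most one of $a$, $b$, $c$, so (i) follows from \eqref{eqn:inv}. Dividing $a$, $b$, $c$ by a uniformizer at $\fm$ does not change $j$, and the same reasoning gives (ii).

If $\mP$ divided one of $a$, $b$, then it would divide both, and hence also $c$. So $\mP\nmid ab$ and $\ord_\mP(j)=6-2p\ord_\mP(c)$. If $\mP\mid c$ we apply \eqref{eqn:inertia}. If $\mP\nmid c$, replace $X$ by $X+a^p$ to get the model $Y^2=X(X+a^p)(X+2c^p)$. It has $a_1=a_3=a_6=0$ and $\ord_\mP(a_4)=1$, so $\mP\mid b_2$ and $\ord_\mP(b_8)=2$. By Tate's algorithm \cite[Section IV.9]{Silverman} the reduction type is III, and $\ord_\mP(\cN)=\ord_\mP(\Delta)-1=5$.
\end{proof}

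The next proposition follows the proof of \cite[Theorem 9]{FS}. Thanks to part (iii) of the lemma, we do not have to assume the Eichler--Shimura conjecture when $2$ is inert.

\begin{prop}\label{prop:Eprime}
If $p$ is large, then $abc$ is coprime to $3$, and $\rb_{E,p}\sim\rb_{E',p}$ for an elliptic curve $E'/K$ with $E'[2]\subseteq E'(K)$ and $j(E')\in\OO_S$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:local} and Theorem~\ref{thm:ll} we have $\rb_{E,p}\sim\rb_{\ff,\varpi}$. The level $\cN_p$ divides $2^8\fm^2$ by \cite[Theorem IV.10.4]{Silverman}. So $\ff$ belongs to a finite computable list, and it is enough to prove the claims for $p$ greater than a constant depending on $\ff$.

Let $\fq\nmid2\fm$, and put
\[
A_\fq=\bigl\{n\in\Z\;:\;n^2\le4\norm(\fq),\quad n\equiv\norm(\fq)+1\ (\mathrm{mod}\ 4)\bigr\}.
\]
Suppose $\fq\nmid p$. As $E$ has full $2$-torsion, $a_\fq(\ff)$ is congruent modulo $\varpi$ to an element of $A_\fq$ if $\fq\nmid abc$, and to $\pm(\norm(\fq)+1)$ if $\fq\mid abc$. Hence $p$ is bounded in terms of $\ff$ unless, for every $\fq\nmid2\fm$, the eigenvalue $a_\fq(\ff)$ is a rational integer congruent to $\norm(\fq)+1$ modulo $4$. We may assume that this is so. In particular $\ff$ has rational eigenvalues.

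Let $\mP\in S$. A principal series representation with trivial central character has even conductor exponent. Moreover, if $\ff$ is a principal series at $\mP$, then $\rho_{\ff,p}(I_\mP)$ is a finite subgroup of $\GL_2(\Q_p)$, and so has order prime to $p$. Thus Lemma~\ref{lem:local}(iii) shows that $\ff$ is in the discrete series at $\mP$, and Theorem~\ref{thm:ES} gives a corresponding elliptic curve $E'$.

We have $4\mid\#E'(\F_\fq)$ for all $\fq\nmid2\fm$. By a theorem of Katz \cite[Theorem 2]{Katz}, a curve isogenous to $E'$ over $K$ has a subgroup of $K$-points of order $4$. If this subgroup is cyclic, then the quotient by its point of order $2$ has full $2$-torsion. So after an isogeny, whose degree we may assume to be less than $p$, we have $E'[2]\subseteq E'(K)$.

By Lemma~\ref{lem:local}(ii) and \eqref{eqn:inertia}, the integer $\ord_\fm(j(E'))$ is non-negative or divisible by $p$. For large $p$ it is therefore non-negative, and $j(E')\in\OO_S$. Finally, if a prime $\fq\mid3$ divides $abc$, then $p$ divides one of the integers $\norm(\fq)+1\pm a_\fq(E')$. These lie between $1$ and $16$.
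\end{proof}

\section{Two Lemmas on $\PGL_2(\F_p)$}\label{sec:group}

Let $p\ge7$ and $G=\PGL_2(\F_p)$. Let $B$ be the stabilizer of $\infty\in\PP^1(\F_p)$, let $U\cong\F_p$ be its group of translations, and let $T_0\subset B$ be the diagonal subgroup. A \textbf{torus} is the image in $G$ of a Cartan subgroup. A torus $T$ has index $2$ in its normalizer $N$, and acts simply transitively on the points of $\PP^1(\F_p)$ that it does not fix. Hence
\begin{equation}\label{eqn:NB}
T\not\subset B\quad\Longrightarrow\quad\#(N\cap B)=2.
\end{equation}
For a subgroup $H$ of $G$ and a non-trivial character $\psi$ of $U$ we put
\[
e_H=\frac1{\#H}\sum_{h\in H}h,\qquad e_\psi=\frac1p\sum_{u\in U}\psi(u)^{-1}u.
\]

The following facts can be read from the character table of $G$ (see \cite[Section 6]{BH}). Every element of $G$ is conjugate to its inverse, so every complex representation is self-dual. There are two irreducible representations of dimension $1$ and two of dimension $p$, and the others have dimension $p\pm1$. One of those of dimension $p$ is the Steinberg representation $\St$, the permutation module on $\PP^1(\F_p)$ modulo its invariant line. Let $\Sigma$ be the set of irreducible representations of dimension greater than $1$ other than $\St$. Then
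\begin{equation}\label{eqn:multone}
\dim\sigma^T=1\qquad\text{for every $\sigma\in\Sigma$ and every torus $T$},
\end{equation}
whereas $\St^T$ has dimension $2$ or $0$ according as $T$ is split or not. The idempotent $e_\psi$ has rank $1$ on $\St$ and on each $\sigma\in\Sigma$, and kills the representations of dimension $1$.

For a non-scalar $\alpha\in M_2(\F_p)$ let $G_\alpha=\F_p[\alpha]^*/\F_p^*$. This is a torus or a conjugate of $U$. The proof of our first lemma uses the multiplicity argument of Sarnak and Xue \cite{SX}.

\begin{lem}\label{lem:indep}
Let $\alpha_1,\dots,\alpha_k\in M_2(\F_p)$ be non-scalar, and suppose that no two of them have a common eigenvector over $\overline\F_p$. If $p>12k^4$ and $\sigma\in\Sigma$, then the sum of the subspaces $\sigma^{G_{\alpha_i}}$ is direct.
\end{lem}
\begin{proof}
Give $\sigma$ an invariant inner product. Let $\alpha$, $\beta$ be two of the matrices, and put $e=e_{G_\alpha}$ and $e'=e_{G_\beta}$. We first bound the norm of $ee'$ on $\sigma$.

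We may assume that $\alpha$ and $\beta$ have trace zero. Then $\alpha^2$, $\beta^2$ and $s=\alpha\beta+\beta\alpha$ are scalars, so $1$, $\alpha$, $\beta$, $\alpha\beta$ span an algebra. This algebra acts absolutely irreducibly, so these four matrices are a basis of $M_2(\F_p)$. In particular $G_\alpha\cap G_\beta=1$. If $c_0+c_1\alpha+c_2\beta+c_3\alpha\beta$ represents an element of $G_\alpha G_\beta$, then $c_0c_3=c_1c_2$. For the product
\[
(z+w\beta)(x+y\alpha)=(xz+syw)+yz\,\alpha+xw\,\beta-yw\,\alpha\beta
\]
this condition reads $yw(2xz+syw)=0$. A non-zero form of bidegree $(2,2)$ has at most $4(p+1)$ zeros on $\PP^1(\F_p)\times\PP^1(\F_p)$. So the equation $ghg'h'=1$ has at most $4(p+1)$ solutions with $g$, $g'\in G_\alpha$ and $h$, $h'\in G_\beta$. The trace of $(ee')^2$ on the regular representation is therefore at most
\[
p(p^2-1)\cdot\frac{4(p+1)}{(p-1)^4}\le12.
\]
On any unitary representation, $\tr((ee')^2)=\tr((ee'e)^2)\ge\lVert ee'\rVert^4$. As $\sigma$ occurs at least $p-1$ times in the regular representation, on $\sigma$ we have $\lVert ee'\rVert^4\le12/(p-1)\le k^{-4}$.

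Now suppose $v_1+\dots+v_k=0$ with $v_i\in\sigma^{G_{\alpha_i}}$, and with $v_1$, say, of largest norm. Then
\[
\lVert v_1\rVert^2\le\sum_{i>1}\lvert\langle v_1,v_i\rangle\rvert\le\frac{k-1}{k}\lVert v_1\rVert^2,
\]
so all the $v_i$ vanish.
\end{proof}

The second lemma supplies the unit Fourier coefficient. Its proof begins with Gelfand's device of an anti-involution.

\begin{lem}\label{lem:unit}
Let $\ell\nmid\#G$ be a prime, and fix an embedding $\overline\Q\subset\overline\Q_\ell$. Let $N$ be the normalizer of a torus $T\not\subset B$. Then there is some $\sigma\in\Sigma$ for which $\kappa_\sigma=\tr(e_\psi e_N\mid\sigma)$ is an $\ell$-adic unit.
\end{lem}
\begin{proof}
As $\ell\nmid\#G$, the algebra $\overline\F_\ell[G]$ is semisimple, and its simple modules are the reductions of the irreducible representations in characteristic zero. We work over $\overline\F_\ell$, and must find $\sigma\in\Sigma$ with $\kappa_\sigma\ne0$.

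Let $w$ be the non-trivial element of $N\cap B$, which exists by \eqref{eqn:NB}. It has the form $y\mapsto y_0-y$, so conjugation by $w$ inverts $U$. The anti-involution $g\mapsto wg^{-1}w$ therefore fixes $e_\psi$ and $e_N$. It preserves conjugacy classes, so it also fixes the central idempotents. Hence $e_Ne_\psi$ is non-zero on $\sigma$ if and only if $e_\psi e_N$ is. On $\sigma\in\Sigma$ both idempotents have rank at most $1$, by \eqref{eqn:multone}. If two idempotents of rank $1$ have non-zero product in both orders, then that product has non-zero trace. So it suffices to show that $x=e_Ne_\psi$ is non-zero on some $\sigma\in\Sigma$.

Suppose not. Since $N\cap U=1$, the element $x$ is non-zero, with support $NU$. It must lie in the simple factor of the group algebra that belongs to $\St$. Thus $\St^N\ne0$. So $T$ is split, with fixed points $y_1$, $y_2\in\F_p$, and $\St^N$ is spanned by $v=[y_1]+[y_2]$. By Fourier inversion, the coefficient of $g^{-1}$ in $x$ is
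\[
\frac{p}{\#G}\tr(ge_Ne_\psi\mid\St)=c\,\Lambda(gv),
\]
where $c\ne0$ is independent of $g$, and $\Lambda$ is the $\psi$-equivariant linear form on $\St$ given by $\Lambda([\infty])=0$ and $\Lambda([y])=\psi(y)$. For $g\in B$ the value $\Lambda(gv)=\psi(gy_1)+\psi(gy_2)$ is a sum of two $p$-th roots of unity. It is non-zero, as $p$ and $\ell$ are odd. Hence $B\subset NU$. But $B\cap NU=(B\cap N)U$ has $2p$ elements, while $B$ has $p(p-1)$.
\end{proof}

\section{Newforms of Prescribed Type and Rank Zero}\label{sec:nonvan}

\subsection{The modular curve}\label{sec:curve}
Let $\cK_0\subset\GL_2(\widehat\Z)$ be the kernel of reduction modulo $2$, and let $\cK\subset\cK_0$ consist of the matrices that are scalar modulo $p$. Then $\cK_0/\cK=G$. Let $X/\Q$ be the compactified modular curve of level $\cK$. It classifies elliptic curves with a basis of the $2$-torsion, and a basis of the $p$-torsion up to scalars. Its non-cuspidal complex points are
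\[
\GL_2(\Q)^+\backslash\bigl(\HH\times\GL_2(\A_f)/\cK\bigr)=\Gamma(2)\backslash(\HH\times G),
\]
where $\HH$ is the upper half-plane, and $G$ acts on the right. The curve $X$ has two geometric components. Its quotient by any subgroup containing a torus is geometrically connected.

Let $\Omega=H^0(X_{\overline\Q},\Omega^1)$. On $\HH\times\{1\}$ each $\omega\in\Omega$ has an expansion
\[
\omega=\sum_{n\ge1}a_n(\omega)\,t^n\,\frac{dt}{t},\qquad t=e^{2\pi i\tau/2p}.
\]
Algebraically, this is the pull-back of $\omega$ to the Tate curve with parameter $t^{2p}$, with bases $\{-1,t^p\}$ and $\{\zeta_p,t^2\}$ of its $2$-torsion and $p$-torsion. There is a non-trivial character $\psi$ of $U$, fixed from now on, such that $a_n(u\omega)=\psi(u)^na_n(\omega)$ for $u\in U$.

We have a decomposition into $G$-modules $\Omega=\bigoplus_f\Omega_f$. Here $f$ runs through the newforms of weight $2$, trivial character and level dividing $4p^2$, and $\Omega_f\otimes\C$ is the space of $\cK$-fixed vectors in the finite part of the automorphic representation $\pi$ generated by $f$. As a $G$-module, this is a sum of copies of the space of vectors in $\pi_p$ fixed by $1+pM_2(\Z_p)$. The latter is an irreducible cuspidal representation of $G$ if $\pi_p$ is supercuspidal, and is otherwise a subquotient of a representation induced from a character of $B$ (see \cite{BH}). So $\Omega_f$ has, up to isomorphism, just one irreducible constituent of dimension greater than $1$. We call it the \textbf{type} of $f$. If the type has dimension $p\pm1$, then $\Omega_f$ has no other constituents.

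The substitution $\tau\mapsto\tau/2p$ identifies $X/T_0$ with $X_0(4p^2)$. Pulling back $f$, we obtain
\[
\omega_f\in\Omega_f^{T_0}\qquad\text{with}\qquad a_n(\omega_f)=a_n(f).
\]
Let $\ell\nmid2p$. By the $q$-expansion principle on $X_0(4p^2)$, the differential $\omega_f$ extends to the smooth model of $X$ over $\overline\Z_\ell$. As $G$ acts on that model,
\begin{equation}\label{eqn:integral}
a_n(g\omega_f)\in\overline\Z_\ell\qquad\text{for all $g\in G$ and $n\ge1$}.
\end{equation}

\subsection{Closed geodesics}
An embedding $K\subset M_2(\Q)$ embeds $\A_K^*$ in $\GL_2(\A)$. We need the following part of a theorem of Waldspurger \cite[Th\'eor\`eme 2]{Wald}. Let $\pi$ be the representation generated by a newform $f$ of weight $2$ and trivial character. If the period
\begin{equation}\label{eqn:period}
\int_{\A^*K^*\backslash\A_K^*}\varphi(x)\,dx
\end{equation}
is non-zero for some smooth vector $\varphi\in\pi$, then $L(f,1)L(f\otimes\chi_K,1)\ne0$.

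\begin{prop}\label{prop:nonvan}
Let $p>4000d^4$ and $\sigma\in\Sigma$. Then there is a newform $f$ of type $\sigma$ such that $L(f,1)L(f\otimes\chi_K,1)\ne0$.
\end{prop}
\begin{proof}
(i) We begin with the cycle. Put $m=(d-1)/4$ and $\alpha_0=\smat01m1$, and embed $K$ in $M_2(\Q)$ by sending $(1+\sqrt d)/2$ to $\alpha_0$. Let
\[
\cA=\{\alpha\in M_2(\Z)\;:\;\tr\alpha=1,\quad\det\alpha=-m,\quad\alpha\equiv\alpha_0\ (\mathrm{mod}\ 2)\}.
\]
For $\alpha\in\cA$ let $C_\alpha\subset\HH$ be the geodesic joining the two fixed points of $\alpha$, oriented towards the one with the larger eigenvalue. As $p\nmid d$, each $G_\alpha$ is a torus. Write $T=G_{\alpha_0}$.

Let $K^+$ be the group of elements of $K$ with positive norm. The compact oriented $1$-manifold
\[
K^+\backslash\bigl(C_{\alpha_0}\times\A_{K,f}^*/(\A_{K,f}^*\cap\cK)\bigr)
\]
maps to $X(\C)$, and so defines a $1$-cycle $Z$. For $\omega\in\Omega_f$, the integral $\int_Z\omega$ is a non-zero constant times the period \eqref{eqn:period}. Here $\varphi$ is the automorphic form attached to $\omega$, translated by an element of $\GL_2(\mathbb R)^+$ that takes the imaginary axis to $C_{\alpha_0}$.

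Write $x\in\A_{K,f}^*$ as $\gamma^{-1}h$ with $\gamma\in\GL_2(\Q)^+$ and $h\in\cK_0$. Then $\alpha=\gamma\alpha_0\gamma^{-1}$ equals $h\alpha_0h^{-1}$, so it belongs to $\cA$. The image of $C_{\alpha_0}\times\{x\}$ is that of $C_\alpha\times\{g\}\subset\HH\times G$, where $g$ is the class of $h$; note that $g\alpha_0g^{-1}\equiv\alpha\pmod p$. For given $\alpha$, the $g\in G$ satisfying this congruence form a single coset $g_\alpha T$, and we take $g_{\alpha_0}=1$. Moreover $Z$ is invariant under $T$, because $(\OO_K\otimes\Z_p)^*$ surjects onto $T$. It follows that the pull-back of $Z$ to $\HH\times G$ has the form
\begin{equation}\label{eqn:lift}
\sum_{\alpha\in\cA}n_\alpha\sum_{g\in g_\alpha T}C_\alpha\times\{g\},\qquad n_\alpha\ge0,\quad n_{\alpha_0}>0.
\end{equation}

\smallskip
(ii) Let $\cA_0$ be the set of $\alpha\in\cA$ for which $C_\alpha$ crosses the imaginary axis. For $\alpha=\smat{r}{s}{s'}{1-r}$ this means that $ss'>0$, and so $\alpha_0\in\cA_0$. We have $(2r-1)^2+4ss'=d$. So there are at most $\sqrt d+1$ choices of $r$, and for each at most $2\sqrt d$ choices of $(s,s')$. Thus the set
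\[
\cA_1=\cA_0\cup\left\{\smat0100,\smat0010\right\}
\]
has at most $4d$ elements, all with entries of absolute value at most $d$.

No two elements of $\cA_1$ have a common eigenvector over $\C$. Indeed, the two eigenlines of $\alpha\in\cA_0$ are irrational and are exchanged by $\Gal(K/\Q)$. If $\alpha'\in\cA_1$ shares one of them, then it shares both, and so $\alpha'=\alpha$ or $\alpha'=1-\alpha$. The second is impossible, as $1-\alpha\not\equiv\alpha\pmod 2$.

Two matrices $\alpha$, $\beta$ over an algebraically closed field have a common eigenvector if and only if $\det(\alpha\beta-\beta\alpha)=0$. For distinct elements of $\cA_1$ this determinant is thus a non-zero integer, of absolute value at most $32d^4<p$. As also $p>12(4d)^4$, Lemma~\ref{lem:indep} applies to the reduction of $\cA_1$ modulo $p$.

By \eqref{eqn:multone} there is a non-zero $v\in\sigma^T$. By the lemma, we can choose $v'\in\sigma$ with $\langle v,v'\rangle\ne0$, and orthogonal to $\sigma^{G_\alpha}$ for all $\alpha\in\cA_1$ other than $\alpha_0$. In particular $v'$ is orthogonal to $\sigma^U$ and to $\sigma^{U^-}$, where $U^-$ is the transpose of $U$.

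\smallskip
(iii) Let $\delta_g$ be the image in $X(\C)$ of the path from $0$ to $i\infty$ in $\HH\times\{g\}$, and put
\[
D=\sum_{g\in G}\langle gv,v'\rangle\,\delta_g.
\]
The starting point of $\delta_g$ depends only on $U^-g$, and its end point only on $Ug$. By the choice of $v'$, the coefficients of $D$ sum to zero over each such coset. So $D$ is a cycle, and its class lies in the $\sigma$-isotypic part of $H_1(X(\C),\C)$. Since $g_\alpha v\in\sigma^{G_\alpha}$, we get from \eqref{eqn:lift} the intersection number
\[
Z\cdot D=\#T\sum_{\alpha\in\cA_0}\pm n_\alpha\langle g_\alpha v,v'\rangle=\pm\#T\cdot n_{\alpha_0}\langle v,v'\rangle\ne0.
\]
The intersection pairing is $G$-invariant and $\sigma$ is self-dual, so the class of $Z$ has a non-zero $\sigma$-component. As $Z$ is a real cycle and $\sigma$ is isomorphic to its complex conjugate, the Hodge decomposition gives a holomorphic differential $\omega$ in the $\sigma$-isotypic part of $\Omega$ with $\int_Z\omega\ne0$. We may take $\omega$ in a single $\Omega_f$. Then $f$ has type $\sigma$, and Waldspurger's theorem completes the proof.
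\end{proof}

\section{Proof of Theorem~\ref{thm:unif}}

\subsection{Integrality of $j$}
Let $E$ and $p$ be as in part (i). Suppose that $\ord_\fq(j(E))<0$ for a prime $\fq$ of residue characteristic $\ell\ge5$. Fix an embedding $\overline\Q\subset\overline\Q_\ell$ inducing $\fq$. The hypotheses are unaffected by quadratic twisting, so we may assume that $E/K_\fq$ is a Tate curve, with parameter $q$ say. Then $q$ is a square in $K_\fq$, because $E[2]$ is rational. It is also a $p$-th power in $K_\fq$, because the image of $\rb_{E,p}$ has order prime to $p$. Thus
\[
q=t_0^{2p},\qquad t_0\in K_\fq^*,\qquad\ord_\fq(t_0)\ge1.
\]

The bases $\{-1,t_0^p\}$ and $\{\zeta_p,t_0^2\}$ define a point $P\in X(\overline\Q)$. As $E[2]$ is rational, $\Gal(\overline K/K)$ acts on $P$ through the projective mod $p$ representation, with values in $G$. By hypothesis its image lies in the normalizer $N$ of a torus $T$. So $P$ maps to a $K$-point of $X/N$. The group $G_\fq$ acts on $\zeta_p$ by the cyclotomic character $\chi_p$ and fixes $t_0^2$. Its image in $G$ is therefore a subgroup of $N\cap T_0$ isomorphic to $\chi_p(G_\fq)$.

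\begin{lem}\label{lem:form}
There are a newform $f$ with $L(f,1)L(f\otimes\chi_K,1)\ne0$ and a differential $\omega\in\Omega_f^N$, such that $a_n(\omega)\in\overline\Z_\ell$ for all $n$ and $a_1(\omega)$ is an $\ell$-adic unit.
\end{lem}
\begin{proof}
Suppose first that $T\subset B$, so that $T=uT_0u^{-1}$ for some $u\in U$. The representation $\Ind_N^G1$ has dimension $p(p+1)/2$, and its constituents of dimension $1$ or $p$ contribute at most $3p+2$ to this. So there is some $\sigma$ of dimension $p\pm1$ with $\sigma^N\ne0$, and then $\sigma^N=\sigma^T$ by \eqref{eqn:multone}. Take $f$ of type $\sigma$ as in Proposition~\ref{prop:nonvan}, and put $\omega=u\omega_f$. As $\Omega_f$ is a sum of copies of $\sigma$, we have $\omega\in\Omega_f^T=\Omega_f^N$. Its coefficients $a_n(\omega)=\psi(u)^na_n(f)$ are as required.

Now suppose that $T\not\subset B$. By \eqref{eqn:NB}, the group $\chi_p(G_\fq)$ has order at most $2$. So $\ell\ne p$ and $\norm(\fq)\equiv\pm1\pmod p$. We claim that $\ell\nmid p^2-1$. Otherwise $p\ge2\ell-1$, so $\ell\not\equiv\pm1\pmod p$, and we must have $\ell^2+1=kp$ for some integer $k$. Then $k\equiv\pm1\pmod\ell$ and $1\le k\le(\ell^2+1)/(2\ell-1)<\ell-1$. Hence $k=1$ and $p$ is even, which is absurd.

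Thus $\ell\nmid\#G$. Choose $\sigma$ as in Lemma~\ref{lem:unit}, take $f$ of type $\sigma$ as in Proposition~\ref{prop:nonvan}, and put $\omega=e_Ne_\psi\omega_f\in\Omega_f^N$. Its coefficients are integral by \eqref{eqn:integral}. The idempotent $e_\psi$ has rank $1$ on $\sigma$ and kills the other constituents of $\Omega_f$, so $e_\psi e_Ne_\psi=\kappa_\sigma e_\psi$ on $\Omega_f$. Since $a_1\circ e_\psi=a_1$, we obtain
\[
a_1(\omega)=a_1(e_\psi e_Ne_\psi\omega_f)=\kappa_\sigma a_1(\omega_f)=\kappa_\sigma,
\]
which is a unit.
\end{proof}

Let $f$ and $\omega$ be as in the lemma, and let $A_f/\Q$ be the abelian variety attached to $f$. By Shimura's algebraicity theorem the two central values are also non-zero for every conjugate of $f$, so $L(A_f,1)L(A_f,\chi_K,1)\ne0$. The theorem of Kolyvagin and Logachev \cite{KL} and Kato \cite[Corollary 14.3]{Kato} says that the $\chi$-part of $A_f(K)$ is finite for each character $\chi$ of $\Gal(K/\Q)$ with $L(A_f,\chi,1)\ne0$. Hence $A_f(K)$ is finite.

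Let $J$ be the Jacobian of $X/N$. By Eichler--Shimura theory, $\omega$ comes from an invariant differential on a power $A_f^r$, by way of a homomorphism $\phi:J\to A_f^r$ defined over $\Q$. Let $P_0$ be the cusp $t=0$ of $X$, and let $\xi\in J(\overline\Q)$ be the class of the image of $P-P_0$. Differences of cusps are torsion by the Manin--Drinfeld theorem, and the sum of the cusps is a rational divisor. So a non-zero multiple of $\xi$ lies in $J(K)$, and $\phi(\xi)$ is torsion. Therefore the $\ell$-adic abelian integral of $\omega$ from $P_0$ to $P$, which is defined using the logarithm of the Jacobian, vanishes.

The Tate curve embeds the open disc $\lvert t\rvert_\ell<1$ in $X$, and $P_0$, $P$ are the points $t=0$, $t=t_0$. On an open disc the abelian integral is given by termwise integration, whether or not the curve has good reduction \cite[Section 3]{KRZ}. Hence
\begin{equation}\label{eqn:sum}
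\sum_{n\ge1}\frac{a_n(\omega)}{n}\,t_0^n=0.
\end{equation}
The first term has valuation $\ord_\fq(t_0)$. For $n\ge2$ we have $n-1>2\ord_\ell(n)\ge\ord_\fq(n)$, since $\ell\ge5$. As $\ord_\fq(t_0)\ge1$, every other term has strictly larger valuation. This contradicts \eqref{eqn:sum}, and proves part (i).

\subsection{Surjectivity}
Let $E$ be as in part (ii), and suppose that $\rb_{E,p}$ is not surjective for some large $p$. Write $E$ as $Y^2=X(X-u)(X+v)$. By scaling $(u,v)$ we find a quadratic twist that is semistable at the primes above $p$. The irreducibility statement of Theorem~\ref{thm:ll} needs no hypothesis beyond this \cite[Theorem 6]{FS}, so $\rb_{E,p}$ is irreducible. As $p$ is unramified in $K$, the determinant is surjective, and the projective image of inertia above $p$ contains an element of order at least $p-1$ \cite[Sections 1.11 and 1.12]{Serre}. By the classification of subgroups of $\GL_2(\F_p)$ \cite[Section 2]{Serre}, the image lies in the normalizer of a Cartan subgroup. So $j(E)\in\OO_K[1/6]$ by part (i).

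Put $\lambda=-v/u$ and $\mu=1-\lambda$. Then
\begin{equation}\label{eqn:jlambda}
j(E)=2^8\,\frac{(1-\lambda\mu)^3}{\lambda^2\mu^2},
\end{equation}
so $\lambda$ and $\mu$ are units at every odd prime at which $j(E)$ is integral. Thus they are units of $\OO_K[1/6]$ with sum $1$. By the theorems of Siegel and Baker, they belong to a finite computable set, and so does $j(E)$. For each non-CM $j$-invariant in this set, the primes for which the image lies in the normalizer of a Cartan subgroup are effectively bounded \cite{MW}. This proves part (ii).

\section{Proof of Theorems~\ref{thm:inert} and~\ref{thm:split}}

Consider the $S$-unit equation
\begin{equation}\label{eqn:sunit}
\lambda+\mu=1,\qquad\lambda,\mu\in\OO_S^*.
\end{equation}
As in \cite{FS}, we call the solutions $(-1,2)$, $(2,-1)$ and $(1/2,1/2)$ \textbf{irrelevant}.

\begin{prop}\label{prop:criterion}
Suppose that every solution to \eqref{eqn:sunit} is irrelevant. Then for large $p$ all solutions to \eqref{eqn:Denes} are trivial.
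\end{prop}
\begin{proof}
Suppose that $(a,b,c)$ is non-trivial, and let $E$ and $E'$ be as in Proposition~\ref{prop:Eprime}. By \eqref{eqn:jlambda}, the curve $E'$ gives a solution to \eqref{eqn:sunit}. This is irrelevant, so $j(E')=1728$ and $E'$ has complex multiplication by $\Z[i]$. Hence the image of $\rb_{E,p}\sim\rb_{E',p}$ lies in the normalizer of the Cartan subgroup $(\Z[i]/p)^*$.

By Theorem~\ref{thm:unif}(i) we have $j(E)\in\OO_K[1/6]$. As $abc$ is coprime to $3$, in fact $j(E)\in\OO_S$. So $\lambda=-b^p/a^p$ and $\mu=2c^p/a^p$ also satisfy \eqref{eqn:sunit}, and $\lambda\in\{-1,2,1/2\}$. Of these only $-1$ is a $p$-th power in $K$. Therefore $a^p=b^p=c^p$. As $K$ is real we get $a=b=c$, a contradiction.
\end{proof}

Freitas and Siksek \cite[Theorem 4]{FS} prove that the squarefree $d$ for which \eqref{eqn:sunit} has only irrelevant solutions have density $1$ among the squarefree integers. This gives Theorem~\ref{thm:split}. Theorem~\ref{thm:inert} follows from the next lemma. It too is contained in \cite{FS}, and we include the short proof.

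\begin{lem}
If $d>5$ and $d\equiv5\pmod8$, then every solution to \eqref{eqn:sunit} is irrelevant.
\end{lem}
\begin{proof}
Here $S=\{2\OO_K\}$. After permuting and rescaling the three terms of the equation, which preserves irrelevance, we may assume that $\lambda\in\OO_K^*$ and $\mu=2^k\eta$ with $k\ge0$ and $\eta\in\OO_K^*$. Let $s$ and $n=\pm1$ be the trace and norm of $\eta$. Then
\[
1-2^ks+4^kn=\norm(\lambda)=\pm1,\qquad s^2-4n=dy^2\quad\text{with $y\in\Z$}.
\]
If $k=0$ then $s^2-4n\in\{-3,5\}$, which is impossible. If $k\ge2$ then $\norm(\lambda)=1$ and $s=2^kn$. So $4^{k-1}-n=d(y/2)^2\equiv5\pmod8$, which forces $k=2$ and $d=5$. If $k=1$ then $s=2n$ or $2n+1$, so $s^2-4n\in\{0,5,8\}$. Only $0$ is possible, and then $\eta=1$ and $(\lambda,\mu)=(-1,2)$.
\end{proof}

\section{Concluding Remarks}

Our argument leaves out two kinds of real quadratic fields.

The first are those in which $2$ ramifies. Step (ii) in the proof of Proposition~\ref{prop:nonvan} uses that a generator of $\OO_K$ is not congruent to its conjugate modulo $2$. This is what stops a geodesic from occurring in \eqref{eqn:lift} with both orientations. It fails for $d\equiv2$, $3\pmod4$, and we prove nothing for these $d$.

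The second are those for which \eqref{eqn:sunit} has further solutions, such as $\Q(\sqrt5)$. Theorem~\ref{thm:unif} holds for them when $d\equiv 1\pmod 4$, but the curve $E'$ of Proposition~\ref{prop:Eprime} need not have complex multiplication. For a given $d\equiv1\pmod8$, the hypothesis of Proposition~\ref{prop:criterion} can be decided by a finite computation.

\end{document}
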